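\documentclass[reqno,10pt]{amsart}
\usepackage[letterpaper,margin=3.3cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Soliton resolution for 2D nonlinear Dirac equations]{Soliton resolution for nonlinear Dirac equations: the 2D equivariant case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of equivariant solutions of arbitrary size for a class of massless nonlinear Dirac equations in 2D. For the honeycomb model of Fefferman and Weinstein we prove soliton resolution in $L^2$, in continuous time and for every vorticity $S\in\Z$. A global solution that stays bounded near the origin is asymptotically the sum of at most one stationary solution, of fixed scale, and an outgoing wave with a logarithmic phase correction. If $S\neq0,-1$, a resolution holds away from the origin without any a priori bound. For the saturable nonlinearity, all equivariant $H^1$ data give global solutions that radiate their entire charge. In each model, equivariant breathers of any size are excluded. The proofs rest on a Liouville theorem for solutions that emit no radiation, and charge is the only conserved quantity they use.
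\end{abstract}
\maketitle

\section{Introduction}

Dirac's equation describes relativistic particles of spin one half. In two space dimensions and without mass, it also governs wave packets concentrated spectrally near a conical point of a honeycomb medium. We consider the nonlinear equation
\be\label{NLD}
i\partial_t\psi=-i(\sigma_1\partial_{x_1}+\sigma_2\partial_{x_2})\psi+W(\psi),\qquad
W(\psi)=\begin{pmatrix}n(|\psi_1|^2,|\psi_2|^2)\,\psi_1\\ n(|\psi_2|^2,|\psi_1|^2)\,\psi_2\end{pmatrix},
\ee
where $\psi(t,x)\in\C^2$, $x\in\R^2$, and $\sigma_1,\sigma_2$ are the first two Pauli matrices. We assume throughout that
\be\label{hyp}
n\in C^2([0,\infty)^2;\R),\qquad n(0,0)=0,\qquad \nabla n\ \text{is bounded},
\ee
and we put $a=\frac12(\partial_1n+\partial_2n)(0,0)$. The charge $\|\psi(t)\|_{L^2}^2$ is conserved.

The main example is the cubic nonlinearity
\be\label{cubic}
n(y,z)=\beta_1y+2\beta_2z,\qquad \beta_1,\beta_2\in\R .
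\ee
For $\beta_1\beta_2>0$ it gives, after normalization, the honeycomb model of Fefferman and Weinstein \cite{FW}. The choices $\beta_1=2\beta_2$ and $\beta_1=-2\beta_2$ give the Kerr and the Soler nonlinearities. A second example, common in optics, is the saturable nonlinearity
\be\label{sat}
n(y,z)=\kappa\,\frac{y+z}{1+y+z},\qquad\kappa\in\R .
\ee

The soliton resolution conjecture predicts that a global solution eventually splits into coherent structures and radiation. For Dirac equations the usual tools are missing, since the energy is unbounded from above and from below. For \eqref{cubic}, the charge is supercritical, and the nonlinearity is of long range unless $a=0$. In this paper we prove the resolution for equivariant solutions.

\subsection{2D Dirac models}
In polar coordinates, a spinor has \emph{vorticity} $S\in\Z$ if it has the form
\be\label{ansatz}
\psi=\begin{pmatrix}\phi_1(r)e^{iS\theta}\\ i\phi_2(r)e^{i(S+1)\theta}\end{pmatrix}.
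\ee
A \emph{global solution of vorticity $S$} is a solution $\psi\in C([0,\infty);H^1(\R^2;\C^2))$ of \eqref{NLD} that has this form at all times. No uniform bound on its $H^1$ norm is assumed.

Most of what is known about the dynamics concerns small solutions. For cubic nonlinearities with null structure, small data in the critical space scatter \cite{BC,BH,CH}. The honeycomb nonlinearity has no null structure. Small, smooth, compactly supported data still give global solutions, because the substitution $\psi=(\partial_t-\sigma\cdot\nabla)\chi$ leads to a wave system covered by \cite{KMS}. Logarithmic phase corrections for small solutions of a 1D Dirac equation were found in \cite{CL}. Large scattering solutions of the cubic Dirac equation were obtained recently in \cite{CHN}. Global attraction to solitary waves was proved for a mean field interaction \cite{KK} and for a nonlinearity concentrated at a point \cite{KoK}.

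Our starting point is the work of Herr, Maul\'en and Mu\~noz \cite{HMM2}, which follows \cite{HMM1}. For $S\ne0,-1$ they prove, by virial identities, that solutions which remain small in $H^1\cap L^\infty$ decay in $L^2_{\rm loc}$. In the massless case this requires a nonlinearity of order at least five, or of order at least three if the solution remains small in a weighted $H^1$ space. They also allow a mass, and nonlinearities more general than ours.

Large solutions need not decay. Let $\cQ$ be the set of $\Phi\in L^2(\R^2;\C^2)$ of vorticity $S$ that are $C^1$ stationary solutions of \eqref{NLD} in $\R^2\setminus\{0\}$ and are $O(|x|^{-1})$ at infinity. Borrelli and Frank \cite{BF} classified the equivariant stationary solutions of the honeycomb model, and found them explicitly in the Kerr case. For \eqref{cubic} with $S\geq1$ and $\beta_1(\beta_1+2\beta_2)>0$, let $Q$ be the spinor \eqref{ansatz} with
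\be\label{Q}
\phi_1=\frac{\sqrt{4S+2}\;r^S}{\big|\beta_1(1+r^{8S+4})+4\beta_2r^{4S+2}\big|^{1/2}},\qquad
\phi_2=-\operatorname{sgn}(\beta_1)\,r^{2S+1}\phi_1 .
\ee
The symmetry $\psi(x_1,x_2)\mapsto\sigma_1\psi(x_1,-x_2)$ changes $S$ into $-S-1$ and defines $Q$ for $S\le-2$. If $S\in\{0,-1\}$ or $\beta_1(\beta_1+2\beta_2)\le0$, we set $Q=0$. Write $Q_\lambda(x)=\lambda^{-1/2}Q(x/\lambda)$ and $Q_0=0$. We check in Appendix \ref{appA} that
\be\label{class}
\cQ=\{e^{i\vartheta}Q_\lambda:\ \vartheta\in\R,\ \lambda\ge0\}\quad\text{for \eqref{cubic}},\qquad \cQ=\{0\}\quad\text{for \eqref{sat}}.
\ee

\subsection{Main results}
For $G\in L^2(\R;\C)$ we define the outgoing wave
\[
\Psi_G(t,x)=\frac{G(t-r)}{\sqrt{2r}}\;e^{-ia|G(t-r)|^2\log t}\begin{pmatrix}e^{iS\theta}\\ e^{i(S+1)\theta}\end{pmatrix}.
\]

\begin{thm}[Soliton resolution]\label{thm1}
Let $n$ be given by \eqref{cubic}. Let $\psi$ be a global solution of vorticity $S\in\Z$ such that
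\be\label{bdd}
\sup_{t\ge0}\|\psi(t)\|_{L^\infty(|x|\le1)}<\infty .
\ee
Then there exist $G\in L^2(\R)$, $\lambda\ge0$ and a real function $\vartheta$ such that
\[
\lim_{t\to\infty}\big\|\psi(t)-e^{i\vartheta(t)}Q_\lambda-\Psi_G(t)\big\|_{L^2(\R^2)}=0 .
\]
Moreover, $\|\psi(0)\|_{L^2}^2=\lambda\|Q\|_{L^2}^2+2\pi\|G\|_{L^2}^2$.
\end{thm}

In particular, all such solutions radiate their whole charge when $S\in\{0,-1\}$, and for every $S$ in the Soler model. Theorem \ref{thm1} follows from a statement for general $n$, most of which needs no bound on the solution.

\begin{thm}\label{thm2}
Assume \eqref{hyp}, and let $\psi$ be any global solution of vorticity $S\in\Z$. There exist $G\in L^2(\R)$ and $\Phi(t)\in\cQ$ such that $\mathcal R(t)=\psi(t)-\Phi(t)-\Psi_G(t)$ has the following properties as $t\to\infty$.
\begin{enumerate}
\item[(i)] $\mathcal R(t)\to0$ in $L^2(\rho<|x|<R)$ for all $0<\rho<R$. If $S\in\{0,-1\}$, then $\cQ=\{0\}$.
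\item[(ii)] If $S\ne0,-1$, then $\mathcal R(t)\to0$ in $L^2(|x|>\rho)$ for all $\rho>0$. The convergence holds in $L^2(\R^2)$ if no charge concentrates at the origin, that is, if
\be\label{noconc}
\lim_{\rho\to0}\limsup_{t\to\infty}\|\psi(t)\|_{L^2(|x|<\rho)}=0 .
\ee
\item[(iii)] If \eqref{bdd} holds, then $\mathcal R(t)\to0$ in $L^2(\R^2)$, for every $S$.
\end{enumerate}
\end{thm}

Condition \eqref{noconc} follows from a uniform bound in $L^p(|x|<1)$ for some $p>2$, and hence from a bound in the critical space $\dot H^{1/2}$. For solutions bounded in $L^\infty(\R^2)$ the condition on $\nabla n$ can be removed by truncating $n$, so higher powers are covered too.

For the saturable model, no hypothesis on the solution remains.

\begin{thm}[Modified scattering for all data]\label{thm3}
Let $n$ be given by \eqref{sat}. For every $S\in\Z$ and every $\psi_0\in H^1(\R^2;\C^2)$ of vorticity $S$, the solution with data $\psi_0$ is global, and there is $G\in L^2(\R)$ such that $\|\psi(t)-\Psi_G(t)\|_{L^2(\R^2)}\to0$ as $t\to\infty$.
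\end{thm}

\begin{cor}\label{cor}
Assume \eqref{hyp}, and let $\psi$ be a global solution of vorticity $S\in\Z$.
\begin{enumerate}
\item[(a)] Suppose that, for some $t_k\to\infty$, $\psi(t+t_k)\to\psi(t)$ in $L^2$ for every $t\ge0$. Then $\psi$ is stationary. Thus there are no periodic or almost periodic breathers of any size.
\item[(b)] In Theorem \ref{thm1}, one has $\lambda=0$ whenever
\[
\|\psi(0)\|_{L^2}\,\sup_{t\geq0}\|\psi(t)\|_{L^\infty}<\|Q\|_{L^2}\|Q\|_{L^\infty}.
\]
\item[(c)] If $a\neq0$ and $G\ne0$, then $\|\psi(t)\|_{H^1}\to\infty$ as $t\to\infty$.
\end{enumerate}
\end{cor}

\begin{rem}
The threshold in (b) is attained by $Q$. In the honeycomb model, a nonzero solution that stays small in $L^2\cap L^\infty$ has $G\neq0$, so its $H^1$ norm diverges. For this nonlinearity the uniform smallness assumed in \cite[Theorem 1.1]{HMM2} therefore holds only for $\psi=0$. This is why we work with the charge.
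\end{rem}

\begin{rem}
We do not treat the massive equation or solutions without symmetry. For \eqref{cubic}, global existence is a hypothesis. We do not know whether \eqref{noconc} can fail, nor whether the phase $\vartheta(t)$ converges.
\end{rem}

\subsection{Comparison with the wave equation}
For the radial energy-critical wave equation, soliton resolution is known for solutions bounded in the critical norm \cite{DKM1,DKM2,DKMM,CDKM1,JL}. The strategy of reducing it to the rigidity of nonradiative solutions is due to Duyckaerts, Kenig and Merle. The closest antecedents of our Proposition \ref{liouville} are the rigidity results of \cite{DKM2,CDKM1,CDKM2}.

Those arguments use a coercive energy, a perturbation theory in the energy space, and channels of energy. Here the first two are unavailable. Moreover, for $S\geq 0$ the components of a free spinor correspond to radial waves in the even dimensions $2S+2$ and $2S+4$, and in even dimensions the exterior energy estimate fails for general data \cite{CKS}. One thing is simpler in our setting: the charge of $Q_\lambda$ is proportional to $\lambda$, so at most one bubble is visible in $L^2$.

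\subsection{Method of proof}
We write the equation as a system for an incoming amplitude $u$ and an outgoing amplitude $v$. The charge flux controls $u$ on outgoing rays and $v$ on incoming rays. As in the 1D arguments of Delgado \cite{De} and Huh \cite{Huh}, this gives pointwise bounds for solutions of any size. It also gives the radiation field $G$.

Since $G\in L^2$, limits of late time translates emit no radiation. For such solutions a time difference gains one power of $r$ at infinity. On the other hand, Gronwall's inequality in the radial variable, a point of view going back to Coron \cite{Co}, shows that a nonzero time difference cannot decay faster than $r^{-j}$, where $j=|S+\frac12|$. A weighted linear estimate, proved by rescaling as in \cite{Si}, brings the decay of the limit close enough to $r^{-j}$. Hence the limit is stationary.

It remains to exclude charge spread over the many scales $1\ll r\ll t$. For $j\ge\frac32$ we apply the same linear estimate, with a weight built like a frequency envelope \cite{Tao}. For $j=\frac12$ the profile $r^{-j}$ has the same charge on every dyadic scale, and we average in time instead.

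\subsection*{Organization of this paper}
Section \ref{s2} constructs the radiation field, and Section \ref{s3} contains the linear estimates. Section \ref{s4} proves local attraction to $\cQ$. Sections \ref{s5} and \ref{s6} treat the interior of the light cone for high and low vorticity. The proofs are completed in Section \ref{s7}. Two ODE computations are deferred to the appendices.

\section{Characteristic identities}\label{s2}

\subsection{Preliminaries}
By symmetry we assume $S\ge0$, and we set $j=S+\frac12$. Define $F=(u,v)$ by
\[
\psi=\frac{e^{iS\theta}}{\sqrt{2r}}\begin{pmatrix}v+u\\ (v-u)e^{i\theta}\end{pmatrix},
\qquad\text{so that}\qquad |F|^2=r|\psi|^2 .
\]
We identify spinors with their variables $F$, and norms in $r$ refer to the measure $dr$. Equation \eqref{NLD} becomes
\be\label{sys}
\cL F:=\Big((\partial_t-\partial_r)u+\frac jr v,\ (\partial_t+\partial_r)v-\frac jr u\Big)=-\frac ir N,
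\qquad N=(\mu u+\nu v,\ \mu v+\nu u).
\ee
The real functions $\mu,\nu$ of $(r,F)$ are given by $\mu+\nu=r\,n(|\psi_1|^2,|\psi_2|^2)$ and $\mu-\nu=r\,n(|\psi_2|^2,|\psi_1|^2)$. Since $r(|\psi_1|^2-|\psi_2|^2)=2\operatorname{Re}(u\bar v)$, hypothesis \eqref{hyp} gives
\be\label{munu}
\begin{gathered}
|\mu|\lesssim|F|^2,\qquad|\nu|\lesssim|u||v|,\qquad\big|\mu-a|F|^2\big|\lesssim r^{-1}|F|^4,\\
|N(r,F)-N(r,F')|\lesssim(|F|+|F'|)^2|F-F'| .
\end{gathered}
\ee

Fix a global solution, and let $q=\int_0^\infty|F(t,r)|^2dr$, which is independent of $t$. Implicit constants may depend on $S$, $n$ and $\psi$. Subscripts indicate further dependence. By the radial Sobolev inequality, $F$ is continuous on $[0,\infty)\times(0,\infty)$ and bounded on bounded time intervals. Therefore \eqref{sys} holds classically along characteristics, and
\be\label{cons}
(\partial_t-\partial_r)|u|^2+(\partial_t+\partial_r)|v|^2=0 .
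\ee

We extend $F$ by zero to $t<0$. For a function $f$ on $\R\times(0,\infty)$, define the integrals over the outgoing and the incoming ray through $(t,r)$:
\[
I_+f(t,r)=\int_r^\infty f(t-r+\xi,\xi)\frac{d\xi}\xi,\qquad I_-f(t,r)=\int_r^\infty f(t+r-\xi,\xi)\frac{d\xi}\xi .
\]
They satisfy $(\partial_t\pm\partial_r)I_\pm f=\mp f/r$. The operator
\[
\T(u,v)=(-jI_-v,\ -jI_+u)
\]
commutes with time translations and with dilations. A solution of $\cL X=0$ that decays at a power rate along all rays satisfies $X=\T X$.

\subsection{The radiation field}
Integrating \eqref{cons} over the forward and the backward characteristic triangle with base in $\{t\}\times[r,2R]$, we get, for $t\ge0$ and $0<r<R$,
\be\label{flux}
\int_r^R\big(|u(t-r+\xi,\xi)|^2+|v(t+r-\xi,\xi)|^2\big)\,d\xi\le\int_r^{2R}|F(t,\xi)|^2d\xi .
\ee
Consequently, for all $t\in\R$ and $r>0$,
\be\label{H}
I_+|u|^2+I_-|v|^2\lesssim r^{-1},\qquad H:=I_+|u|+I_-|v|\lesssim r^{-1/2}.
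\ee
Identity \eqref{cons} also shows that, for every $A\in\R$,
\be\label{mono}
t\mapsto\int_{t-A}^\infty|F(t,r)|^2dr\quad\text{is nonincreasing for } t>\max(A,0).
\ee

\begin{lem}\label{rad}
There is $G\in L^2(\R)$ such that $v(t,t-s)e^{ia|G(s)|^2\log t}\to G(s)$ as $t\to\infty$, for every $s\in\R$. For $t\ge0$ and $r\ge\rho$,
\be\label{point}
|v|\lesssim_\rho|G(t-r)|+H,\qquad|G(t-r)|\lesssim_\rho|v|+H,\qquad|u|\lesssim_\rho|u(0,t+r)|+H .
\ee
Moreover, for every $A\in\R$,
\be\label{wave}
\lim_{t\to\infty}\|\psi(t)-\Psi_G(t)\|_{L^2(|x|>t-A)}=0 .
\ee
\end{lem}

\begin{proof}
Parametrize the outgoing ray $t-r=s$ by $\xi=r$. Along it, $v'=\xi^{-1}(ju-i\nu u-i\mu v)$. Since $\mu$ is real,
\[
\big||v|'\big|\le\xi^{-1}\big(j|u|+C|u|^2|v|\big).
\]
Use \eqref{H} and Gronwall's inequality in both directions. It follows that $|v|$ has a limit $\ell$, that $|v|-\ell=O_s(\xi^{-1/2})$, and that the first two bounds in \eqref{point} hold with $\ell$ in place of $|G|$. The same argument on the incoming ray, which ends at $(0,t+r)$, gives the third bound.

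In particular, $F$ remains bounded as $\xi\to\infty$ on the outgoing ray. By \eqref{munu} and \eqref{H}, the function $(\mu-a\ell^2)/\xi$ is integrable at infinity, and so is the derivative of $ve^{ia\ell^2\log\xi}$. Call the limit $G(s)$. Then $|G(s)|=\ell$, and $\log\xi-\log t\to0$ on the ray. Fatou's lemma gives $\|G\|_{L^2}^2\le q$.

On $|r-t|\le A'$, convergence in $L^2$ follows from \eqref{point} and dominated convergence. On $r>t+A'$, both $\psi$ and $\Psi_G$ are small in $L^2$ for large $A'$, uniformly in $t$, by \eqref{mono}. This proves \eqref{wave}.
\end{proof}

From now on we write
\[
g(s)=|G(s)|+|F(0,|s|)|\in L^2(\R),\qquad g_\pm=g(t\pm r),\qquad
Kg(t,r)=\int_{|s-t|\ge r}\frac{g(s)}{|s-t|}\,ds .
\]
The next lemma absorbs the nonlinearity, including its long-range part, into an error term.

\begin{lem}\label{dec}
Let $Y=\T F$, $E=F-Y$ and $Z=\T E$. For $t\in\R$ and $r\ge1$ we have $Y=\T Y+Z$ and
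\[
|Y|\lesssim r^{-1/2},\qquad|E_1|\lesssim g_++r^{-3/2},\qquad|E_2|\lesssim g_-+r^{-3/2},\qquad|Z|\lesssim Kg+r^{-3/2}.
\]
Moreover, $Y_1=0$ for $t\leq 0$.
\end{lem}

\begin{proof}
The claims on $Y$ follow from the definition and \eqref{H}. Let $t\ge0$ and $\ell=|G(t-r)|$. If $\ell\ge1$, then $|E_2|\lesssim\ell$ by \eqref{point}. Suppose that $\ell\le1$. Along the outgoing ray,
\[
E_2'=-i\xi^{-1}(\mu E_2+\mu Y_2+\nu u),\qquad|E_2|\to\ell,\qquad |v|\lesssim\ell+\xi^{-1/2}.
\]
The term $\mu E_2$ does not change the modulus. Hence, by \eqref{munu} and \eqref{H},
\[
|E_2(t,r)|\lesssim\ell+\int_r^\infty\Big[(\ell^2+\xi^{-1}+|u|^2)\xi^{-1/2}+|u|^2(\ell+\xi^{-1/2})\Big]\frac{d\xi}\xi\lesssim\ell+r^{-3/2}.
\]
The bound on $E_1$ is proved in the same way on the incoming ray, with $\ell=|u(0,t+r)|$.

For $t<0$ we have $E_1=0$ and $E_2(t,r)=-Y_2(0,r-t)=(E_2-v)(0,r-t)$, so the same bounds hold. Finally, the substitution $s=t\pm(2\xi-r)$ gives $I_+g_++I_-g_-\le Kg$, and the bound on $Z$ follows.
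\end{proof}

For $A>0$ put $\ve_A=\|g\|_{L^2(|s|>A)}$ and $B_A=1+\|g\|_{L^1(-A,A)}$. Lemma \ref{dec} gives, for $r\ge1$ and $1\leq R<t-A$,
\be\label{EZ}
|Z(t,r)|\lesssim\ve_Ar^{-1/2}+B_Ar^{-1},\qquad\int_R^{t-A}|E(t,r)|^2dr\lesssim\ve_A^2+R^{-2}.
\ee

\section{Linear estimates}\label{s3}

In this section functions are Borel, and identities involving $\T$ hold at every point. We write
\[
\Pi_\rho=\R\times[\rho,\infty),\qquad\varpi(t,r)=(r+|t|)^{1/8}r^{-3/8},\qquad\Delta_hX(t,r)=X(t+h,r)-X(t,r).
\]
Note that $I_\pm\varpi\lesssim\varpi$.

\subsection{Nonradiative linear waves}

\begin{lem}\label{gron}
Let $m\ge0$ satisfy $m(r)\le M(r):=\int_r^\infty(j+C/\xi)\,m(\xi)\,\frac{d\xi}{\xi}<\infty$ for $r\ge\rho$. If $r^jM(r)\to0$ as $r\to\infty$, then $m=0$ on $[\rho,\infty)$.
\end{lem}

\begin{proof}
The function $r^je^{-C/r}M(r)$ is nonnegative and nondecreasing, and it tends to zero.
\end{proof}

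\begin{lem}\label{shift}
Let $X=(u,v)$ satisfy $|X|\lesssim_\rho\varpi$ on each $\Pi_\rho$. Suppose that $u$ is locally absolutely continuous on incoming rays, and $v$ on outgoing rays. Suppose also that
\[
|X|+r'|(\partial_t-\partial_r)u|+r'|(\partial_t+\partial_r)v|\le\Lambda
\]
at the points $(t',r')$ with $r'\ge r$ and $|t'-t|\le r'-r+1$. Then $|\Delta_h\T X(t,r)|\le6j\Lambda/r$ for $0<h\le1$.
\end{lem}

\begin{proof}
The points $(t+h-r+\xi,\xi)$ and $(t-r+\xi+\frac h2,\xi+\frac h2)$ lie on the same incoming ray. The values of $u$ at these points differ by at most $h\Lambda/(2\xi)$. Therefore, up to an error of at most $h\Lambda/(2r)$,
\[
I_+u(t+h,r)=\int_{r+h/2}^\infty u(t-r+\xi,\xi)\frac{d\xi}{\xi-h/2}.
\]
The right side differs from $I_+u(t,r)$ by at most $h\Lambda/r$. The estimate for $I_-v$ is symmetric.
\end{proof}

\begin{lem}\label{comp}
Let $j\ge\frac12$ and $\rho_k\to0$. Let $Y_k=\T Y_k+Z_k$ on $\Pi_{\rho_k}$, and assume that for every $\rho>0$,
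\[
\limsup_{k\to\infty}\ \sup_{\Pi_\rho}|Y_k|/\varpi<\infty,\qquad\lim_{k\to\infty}\ \sup_{\Pi_\rho}|Z_k|/\varpi=0 .
\]
Then a subsequence of $Y_k$ converges at every point to $c\,r^{-j}(1,-1)$, for some $c\in\C$.
\end{lem}

\begin{proof}
\emph{Step 1: convergence.} A change of variables gives
\[
I_\pm I_\mp f(t,r)=\int_r^\infty\int_{|t'-t|<\xi-r}\frac{f(t',\xi)\,dt'\,d\xi}{\xi\,(\xi+r\pm(t'-t))},
\]
and the kernel is integrable against $\varpi$. Along a subsequence, $Y_k/\varpi$ converges weakly-$*$ in $L^\infty(\Pi_\rho)$ for every $\rho$. Hence $Y_k=\T^2Y_k+\T Z_k+Z_k$ converges at every point. By dominated convergence, the limit satisfies $Y=\T Y$, and $|Y|\lesssim_\rho\varpi$ on $\Pi_\rho$.

\emph{Step 2: the limit is stationary.} Fix $0<h\le1$. Suppose that $X=\T X$ and that $|X|\lesssim_\rho(r+|t|)^{1/8}r^{-\alpha}$ on each $\Pi_\rho$, with $\alpha\ge\frac38$. By Lemma \ref{shift}, $\Delta_hX$ has the same two properties with $\alpha+1$ in place of $\alpha$. Thus, for a large integer $l$, the function $X=\Delta_h^lY$ has them with $\alpha-\frac18>j$.

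Fix $(t,\rho)$. For $r\ge\rho$, let $m(r)$ be the supremum of $\max(|X_1|,|X_2|)$ over the set $\{r'\ge r,\ |t'-t|\le r'-\rho\}$. Rays issued from this set remain in it, so $m(r)\le j\int_r^\infty m\,d\xi/\xi$. Also $m=O(r^{1/8-\alpha})$. Lemma \ref{gron} gives $X(t,\rho)=0$.

So $\Delta_h^lY=0$, and $k\mapsto Y(t+kh,r)$ is a polynomial on $\Z$. It grows at most like $|k|^{1/8}$, so it is constant. Since $h$ is arbitrary, $Y$ does not depend on $t$. The equation now reads $(Y_1\pm Y_2)'=\pm j(Y_1\pm Y_2)/r$, and decay at infinity leaves only $c\,r^{-j}(1,-1)$.
\end{proof}

\subsection{A weighted estimate}
Let $j\ge\frac32$, and put
\[
\Omega(\tau,\varrho)=(1+|\tau|)^{1/8}\max(\varrho^{-3/8},\varrho^{1/4-j}).
\]
We call $w:\Pi_1\to[0,\infty)$ \emph{admissible} if
\[
w(t+r\tau,r\varrho)\le2\,\Omega(\tau,\varrho)\,w(t,r)\qquad\text{whenever } r\geq1,\ r\varrho\ge1 .
\]
Sums and positive multiples of admissible weights are admissible. The weight $r^{-\alpha}$ is admissible for $\frac38\le\alpha\le j-\frac14$.

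\begin{prop}\label{weighted}
Let $j\ge\frac32$. There are $C$ and $R_0$, depending only on $j$, with the following property. If $w>0$ is admissible, $Y=\T Y+Z$ on $\Pi_1$, and $Y/w$ is bounded, then
\[
\sup_{\Pi_1}\frac{|Y|}w\le C\Big(\sup_{\Pi_1}\frac{|Z|}w+\sup_{t\in\R,\,1\le r\le R_0}\frac{|Y|}w\Big).
\]
\end{prop}

\begin{proof}
Otherwise there are $w_k,Y_k,Z_k$ such that $\sup|Y_k|/w_k=1$, $|Z_k|\le w_k/k$, and $|Y_k|\le w_k/k$ for $r\le k$. Choose a point $(t_k,r_k)$ where $|Y_k|\ge w_k/2$. Then $r_k>k$ for $k\ge3$. The functions
\[
Y_k^*(\tau,\varrho)=\frac{Y_k(t_k+r_k\tau,r_k\varrho)}{w_k(t_k,r_k)}
\]
are bounded by $2\Omega$ and satisfy $|Y_k^*-\T Y_k^*|\le2\Omega/k$. By Lemma \ref{comp}, a subsequence converges to $c\varrho^{-j}(1,-1)$. The bound $2\Omega(0,\varrho)=2\varrho^{1/4-j}$ for $\varrho\le1$ forces $c=0$. This contradicts $|Y_k^*(0,1)|\ge\frac12$.
\end{proof}

\subsection{An estimate up to the origin}
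The following lemma is proved in Appendix \ref{appB}.

\begin{lem}\label{planch}
Let $j\ge\frac12$. Let $X$ be bounded on $\R\times(0,L]$ and vanish for $t$ outside a bounded interval. Suppose that $r\mapsto X(\cdot,r)$ is continuous into $L^2_t$, and that $\cL X$ is bounded for $\rho\le r\le L$, for each $\rho>0$. Then
\[
\sup_{0<r\le L}r^{1/4}\|X(\cdot,r)\|_{L^2_t}\le C_j\Big(L^{1/4}\|X(\cdot,L)\|_{L^2_t}+\int_0^Lr^{1/4}\|\cL X(\cdot,r)\|_{L^2_t}\,dr\Big).
\]
\end{lem}

\section{Attraction to stationary solutions}\label{s4}

\subsection{A Liouville theorem}

\begin{prop}\label{liouville}
Let $X$ be a continuous solution of \eqref{sys} on $\R\times(0,\infty)$ such that $|X|\lesssim_\rho r^{-1/2}$ on each $\Pi_\rho$. Then $X$ does not depend on $t$.
\end{prop}

\begin{proof}
Integrating along rays from infinity, we find
\[
X=\T X+\mathcal N,\qquad\mathcal N=\big(-iI_-N_1(r,X),\ iI_+N_2(r,X)\big).
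\]
We first show that $|X|\lesssim r^{1/4-j}$ on $\Pi_1$. For $j=\frac12$ there is nothing to prove. Let $j\ge\frac32$, and suppose that $|X|\lesssim r^{-\alpha}$ with $\alpha\ge\frac12$. Then $|\mathcal N|\lesssim r^{-3\alpha}$. Apply Proposition \ref{weighted} with
\[
w=r^{-\alpha'}+\eta r^{-1/2},\qquad\alpha'=\min(3\alpha,j-\tfrac14),
\]
and let $\eta\to0$. This gives $|X|\lesssim r^{-\alpha'}$. After finitely many steps the claim follows.

Fix $0<h\le1$, and let $m(r)$ be the supremum over $\Pi_r$ of $\max(|\Delta_hX_1|,|\Delta_hX_2|)$. By \eqref{munu},
\be\label{dN}
|\Delta_h\mathcal N(t,r)|\lesssim_\rho\int_r^\infty\xi^{-2}m(\xi)\,d\xi\le\frac{m(r)}r,\qquad r\ge\rho .
\ee
Lemma \ref{shift} gives $|\Delta_h\T X|\lesssim r^{-j-3/4}$ on $\Pi_1$. Hence $m(r)\lesssim r^{-j-3/4}+m(r)/r$, and so $m(r)=O(r^{-j-3/4})$ at infinity.

Finally, the identity $\Delta_hX=\T\Delta_hX+\Delta_h\mathcal N$ and \eqref{dN} give
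\[
m(r)\le\int_r^\infty\Big(j+\frac{C_\rho}\xi\Big)m(\xi)\frac{d\xi}\xi,\qquad r\geq\rho .
\]
By Lemma \ref{gron}, $m=0$.
\end{proof}

\begin{lem}\label{half}
If $j=\frac12$, then $\cQ=\{0\}$.
\end{lem}

\begin{proof}
Let $(u,v)\in\cQ$ and $m=\max(|u|,|v|)$. Integrating from infinity, we obtain the inequality of Lemma \ref{gron} on every $[\rho,\infty)$. By Cauchy--Schwarz, $r^{1/2}M(r)\lesssim\|m\|_{L^2(r,\infty)}\to0$. Hence $m=0$.
\end{proof}

\subsection{Limits of time translates}

\begin{prop}\label{omega}
Every sequence of times tending to infinity has a subsequence $t_k$ for which there is $F_*\in\cQ$ with
\[
F(t_k+t)\to F_*\quad\text{in }L^2(\rho,R),\qquad\text{for all }t\in\R\text{ and }0<\rho<R .
\]
\end{prop}

\begin{proof}
Let $F_k=F(\cdot+t_k,\cdot)$ and $g_k=g(\cdot+t_k)$. Then $g_k\to0$ in $L^2_{\rm loc}(\R)$. Along a subsequence, $g_k\to0$ pointwise on a set $\Sigma$ of full measure. We use the coordinates $s=t-r$ and $p=t+r$. In these coordinates,
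\[
2\partial_pv_k=\Gamma(r,u_k,v_k):=r^{-1}(ju_k-iN_2),\qquad2\partial_su_k=r^{-1}(-jv_k-iN_1).
\]
By \eqref{point}, for $r\ge\rho$,
\be\label{bk}
|v_k|\lesssim_\rho g_k(s)+r^{-1/2},\qquad|u_k|\lesssim_\rho g_k(p)+r^{-1/2}.
\ee

\emph{Step 1: asymptotic equicontinuity.} Fix a compact rectangle in $\{p>s\}$, on which constants may depend. We consider points of it whose coordinates lie in $\Sigma$. Since $|N_2|\lesssim|F|^2|v|$, for $s\in\Sigma$ and large $k$ we have $|\partial_pv_k|\lesssim1+g_k(p)^2$. The analogous bound holds for $\partial_su_k$. Hence
\be\label{lip}
\limsup_k|v_k(s,p)-v_k(s,p')|\lesssim|p-p'|,\qquad\limsup_k|u_k(s,p)-u_k(s',p)|\lesssim|s-s'| .
\ee
These bounds also hold on larger rectangles, with larger constants.

We now compare two outgoing rays $s,s'\in\Sigma$, up to a large value $p=P$. Let $r,r'$ be the corresponding radii, and let $\delta_k(p)=v_k(s,p)-v_k(s',p)$. Then $|\delta_k'|\le\mathcal A_k|\delta_k|+\mathcal B_k$, where, by \eqref{munu} and \eqref{bk},
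\begin{align*}
\mathcal A_k&\lesssim r^{-1}\big(g_k(s)^2+g_k(s')^2+g_k(p)^2\big)+r^{-2},\\
\mathcal B_k&=\big|\Gamma(r,u_k(s,p),v_k(s',p))-\Gamma(r',u_k(s',p),v_k(s',p))\big| .
\end{align*}
Thus $\limsup_k\int^P\mathcal A_k\,dp\lesssim1$, uniformly in $P$. For large $k$ we have $\mathcal B_k\le C_P(1+g_k(p)^2)$. Since $\Gamma$ is locally Lipschitz, \eqref{lip} gives $\limsup_k\mathcal B_k(p)\le C_P|s-s'|$ for $p\in\Sigma$. Fatou's lemma then gives $\limsup_k\int^P\mathcal B_k\,dp\le C_P|s-s'|$. Finally, $\limsup_k|\delta_k(P)|\lesssim P^{-1/2}$ by \eqref{bk}. Gronwall's inequality, backward from $P$, yields
\[
\limsup_k|v_k(s,p)-v_k(s',p)|\lesssim P^{-1/2}+C_P|s-s'|\qquad\text{for all large }P .
\]
The same argument on incoming rays, starting at $s=-P$, gives the corresponding bound for $u_k(s,p)-u_k(s,p')$. Together with \eqref{lip}, this provides a modulus of continuity for $F_k$ in the limit $k\to\infty$.

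\emph{Step 2: passage to the limit.} Extract a subsequence that converges on a countable dense subset of $\Sigma^2\cap\{p>s\}$. By Step 1 it converges at every point of $\Sigma^2\cap\{p>s\}$, and the limit extends to a continuous function $F_*$ on $\{p>s\}$. By \eqref{bk}, $|F_*|\lesssim_\rho r^{-1/2}$ on $\Pi_\rho$.

On a ray $s\in\Sigma$, the function $\Gamma(r,u_k,v_k)$ converges almost everywhere and is locally bounded by $C(1+g_k(p)^2)$. So it converges in $L^1_{\rm loc}$. The same holds on the incoming rays $p\in\Sigma$. Hence $F_*$ solves \eqref{sys} along these rays, and along all rays by continuity. By Proposition \ref{liouville}, $F_*$ is stationary.

For fixed $t$, we have $F_k(t,r)\to F_*(r)$ for almost every $r$. By \eqref{bk}, the convergence holds in $L^2(\rho,R)$. Fatou's lemma gives $F_*\in L^2(0,\infty)$, so $F_*\in\cQ$.
\end{proof}

\begin{lem}\label{nc}
If $n$ is bounded, then \eqref{noconc} holds.
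\end{lem}

\begin{proof}
Fix a real $\chi\in C_c^\infty(0,1)$ with $\int\chi^2=1$, and let $X=\chi(t-t_0)F$ with $t_0\ge0$. Then $|\cL X|\lesssim|X|+|\chi'(t-t_0)F|$. Apply Lemma \ref{planch} with a fixed $L$, so small that the term $|X|$ is absorbed. The boundary term is bounded by \eqref{point}, and the term with $\chi'$ is bounded by the charge. Thus, uniformly in $t_0$ and $\rho\le L/2$,
\be\label{avg}
\int\chi(t-t_0)^2\int_0^{2\rho}|F(t,r)|^2dr\,dt\lesssim\rho^{1/2}.
\ee

Let $c(t)=\int\eta(r/\rho)|F(t,r)|^2dr$, where $0\le\eta\le1$ is smooth, equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. By \eqref{cons} and conservation of charge,
\[
c'(t)=\rho^{-1}\int\eta'(r/\rho)\,(|v|^2-|u|^2)\,dr .
\]
For an element of $\cQ$, the quantity $|v|^2-|u|^2$ is constant by \eqref{cons}, hence zero. So Proposition \ref{omega} gives $c'(t)\to0$. Together with \eqref{avg}, this yields $\limsup_{t\to\infty}c(t)\lesssim\rho^{1/2}$.
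\end{proof}

\section{High vorticity: bounds inside the light cone}\label{s5}

\begin{prop}\label{high}
Let $j\ge\frac32$. For $A>0$, $R\ge1$ and $t_0>R+A$,
\[
\int_R^{t_0-A}|F(t_0,r)|^2dr\lesssim\ve_A^2+\frac{B_A^2}R .
\]
The constant is independent of $A$, $R$ and $t_0$.
\end{prop}

\begin{proof}
Let $g^A=g\mathbf 1_{|s|>A}$, and define
\[
\gamma(\varrho)^2=\int_\R g^A(s)^2\min\Big(\frac{|s-t_0|}\varrho,\frac\varrho{|s-t_0|}\Big)^{1/4}ds .
\]
Then
\[
\int_0^\infty\gamma(\varrho)^2\frac{d\varrho}\varrho=8\ve_A^2,\qquad\gamma(\varrho')\le\max(\varrho/\varrho',\varrho'/\varrho)^{1/8}\gamma(\varrho).
\]
Put $D=r+|t-t_0|$. When $(t,r)$ is replaced by $(t+r\tau,r\varrho)$, the quantity $D$ increases or decreases by a factor of at most $2(1+|\tau|)\max(\varrho,\varrho^{-1})$. Since $\frac58\le j-\frac14$, the weight $r^{-1/2}\gamma(D)$ is admissible.

We claim that
\be\label{Kg}
Kg^A(t,r)\lesssim r^{-1/2}\gamma(D).
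\ee
By Cauchy--Schwarz, it suffices to prove
\[
\int_{|s-t|\ge r}\big(y^{1/4}+y^{-1/4}\big)\frac{ds}{|s-t|^2}\lesssim\frac1r,\qquad y=\frac{|s-t_0|}D .
\]
On the domain of integration $y\le2|s-t|/r$, which takes care of $y^{1/4}$. The term $y^{-1/4}$ is bounded where $y\ge\frac14$. Where $y<\frac14$ we have $|s-t|\ge D/4$, so this region contributes $O(1/D)$. This proves \eqref{Kg}.

By Lemma \ref{dec} and \eqref{Kg}, $|Z|\lesssim w$ for the admissible weight
\[
w=r^{-1/2}\gamma(D)+B_Ar^{-1}+\eta r^{-1/2},\qquad\eta>0 .
\]
The quotient $Y/w$ is bounded, and $|Y|\lesssim1\lesssim w$ for $1\le r\le R_0$. Apply Proposition \ref{weighted} and let $\eta\to0$. At $t=t_0$ we obtain
\[
|Y(t_0,r)|\lesssim r^{-1/2}\gamma(r)+B_Ar^{-1}.
\]
Now integrate the square over $r\ge R$, and use $F=Y+E$ and \eqref{EZ}.
\end{proof}

\section{Low vorticity: bounds inside the light cone}\label{s6}

\begin{prop}\label{low}
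Let $j=\frac12$. Assume either that \eqref{bdd} holds or that $n$ is given by \eqref{sat}. Then
\[
\int_0^{t-A}|F(t,r)|^2dr\lesssim\ve_A^2\qquad\text{for all }t>A>0 .
\]
\end{prop}

\begin{proof}
By Proposition \ref{omega} and Lemma \ref{half}, $F(t)\to0$ in $L^2_{\rm loc}(0,\infty)$. By \eqref{flux},
\[
H(t,r)\lesssim r^{-1/2}\|F(t)\|_{L^2(r,2R)}+R^{-1/2}\qquad(R>r).
\]
Hence $H(t,r)\to0$ as $t\to\infty$, for every $r>0$.

\emph{Step 1: a linear inequality.} Let $0<\rho\le\frac12$ and $T_0\geq1$. We construct $F^\flat$ such that $|F^\flat|\le|F|$, $|F-F^\flat|\lesssim_\rho g_-$ and, for $t\ge T_0$,
\be\label{flat}
|\cL F^\flat|\le V(r)|F^\flat|+C_\rho\mathbf 1_{r\ge\rho}\Big(\frac{g_-+g_+}r+\frac{g_-g_+}{r^{1/2}}\Big).
\ee
Here $V=C$ on $(0,2\rho]$, with $C$ independent of $\rho$, and $V=C_\rho r^{-1}\sup_{t\ge T_0}H(t,r)^2$ for $r>2\rho$.

Under \eqref{bdd} we take $F^\flat=F$. The second bound in \eqref{point}, used at $r=1$ and at $t=0$, shows that $g$ is bounded. For $r\le1$ we have $|N|/r\lesssim|\psi|^2|F|\lesssim|F|$. For $r\ge\rho$, \eqref{point} gives $|F|\lesssim_\rho1$ and $|F|^2\lesssim_\rho H^2+g_-+g_+$. This proves \eqref{flat}.

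For \eqref{sat} we have $\nu=0$ and $|\mu|\lesssim\min(r,|F|^2)$. Let $B=\{|G|>1\}$. Let $0\le\zeta\le1$ be smooth, equal to $0$ for $r\le\rho$ and to $1$ for $r\ge2\rho$. Put
\[
b=\zeta(r)\mathbf 1_B(t-r),\qquad F^\flat=(u,(1-b)v).
\]
If $t-r\in B$ and $r\ge\rho$, then $|F|\lesssim_\rho g_-$ by \eqref{point}. Since $\mathbf 1_B(t-r)$ is constant on outgoing rays,
\[
\cL F^\flat=-\frac{i\mu}rF^\flat-\frac{jb}r(v,u)-\zeta'\mathbf 1_B(t-r)\,(0,v).
\]
The last two terms are $O_\rho(g_-/r)$ and vanish for $r<\rho$. For $r\le2\rho$ we bound the first term using $|\mu|\lesssim r$. For $r>2\rho$ and $t-r\notin B$ we argue as in the bounded case. For $r>2\rho$ and $t-r\in B$ we use
\[
|\mu|/r\lesssim r^{-1/2}|F|\lesssim_\rho r^{-1/2}g_-,\qquad|F^\flat|=|u|\lesssim_\rho g_++r^{-1/2}.
\]
Thus \eqref{flat} holds again.

\emph{Step 2: the region $r\le\ve T$.} Choose $\rho$ small, and then $T_0$ large, so that $C_j\|V\|_{L^1}\le\frac12$. This is possible by \eqref{H} and dominated convergence. Fix a real $\chi\in C_c^\infty(1,2)$ with $\int\chi^2=1$. For $T\ge T_0$, apply Lemma \ref{planch} to $X=\chi(t/T)F^\flat$ with $L=T$.

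The term containing $V$ is absorbed, and $\|X(\cdot,T)\|_{L^2_t}\lesssim1$ by \eqref{point}. The terms $g_\pm/r$ contribute $O(T^{1/4})$. By Cauchy--Schwarz in $r$, the remaining terms satisfy
\begin{align*}
\int_0^Tr^{-1/4}\|g_-g_+\|_{L^2_t}\,dr&\lesssim T^{1/4}\|g\|_{L^2}^2,\\
\frac1T\int_0^Tr^{1/4}\|\chi'(t/T)F^\flat\|_{L^2_t}\,dr&\lesssim T^{-1/4}(Tq)^{1/2}.
\end{align*}
Hence $\|X(\cdot,r)\|_{L^2_t}\lesssim(T/r)^{1/4}$ for $r\le T$. Since $|F-F^\flat|\lesssim g_-$, we obtain, for $0<\ve<1$,
\be\label{inner}
\frac1T\int\chi(t/T)^2\int_0^{\ve T}|F|^2dr\,dt\lesssim\ve^{1/2}.
\ee

\emph{Step 3: the region $r\ge\ve T$.} With $Y$ and $Z$ from Lemma \ref{dec}, put $Y_T(\tau,\varrho)=T^{1/2}Y(T\tau,T\varrho)$, and define $Z_T$ likewise. Then $|Y_T|\lesssim\varrho^{-1/2}$. By \eqref{EZ}, with $A$ arbitrarily large, $\varrho^{1/2}Z_T\to0$ uniformly on each $\Pi_\rho$ as $T\to\infty$. So Lemma \ref{comp} applies along every sequence $T\to\infty$. The first component of $Y_T$ vanishes for $\tau<0$, which forces $c=0$. Thus $Y_T\to0$ pointwise. By dominated convergence and \eqref{EZ},
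\be\label{outer}
\limsup_{T\to\infty}\frac1T\int\chi(t/T)^2\int_{\ve T}^{t-A}|F|^2dr\,dt\lesssim\ve_A^2 .
\ee

By \eqref{mono}, $\int_0^{t-A}|F(t)|^2dr$ is nondecreasing in $t$. By \eqref{inner} and \eqref{outer}, its limit is $O(\ve^{1/2}+\ve_A^2)$. Letting $\ve\to0$ completes the proof.
\end{proof}

\section{End of proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}\label{s7}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\cQ_\psi\subset\cQ$ be the set of limits of $F(t_k)$ in $L^2_{\rm loc}(0,\infty)$ along sequences $t_k\to\infty$. By Proposition \ref{omega}, we can choose $\Phi(t)\in\cQ_\psi$ such that $F(t)-\Phi(t)\to0$ in $L^2_{\rm loc}(0,\infty)$. Also $\Psi_G(t)\to0$ on bounded sets, in $L^2$. Together with Lemma \ref{half}, this proves (i).

Let $j\ge\frac32$. By Proposition \ref{high} and Fatou's lemma,
\be\label{tight}
\sup_{\Phi\in\cQ_\psi}\int_R^\infty|\Phi|^2dr\lesssim\ve_A^2+\frac{B_A^2}R .
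\ee
Split $\{r>\rho\}$ at $r=R$ and $r=t-A$. On the first piece we use (i). On the second piece, each of $\psi$, $\Phi$ and $\Psi_G$ has squared norm $O(\ve_A^2+B_A^2/R)$. On the third piece we use \eqref{wave} and \eqref{tight}. Hence
\[
\limsup_{t\to\infty}\|\mathcal R(t)\|_{L^2(|x|>\rho)}^2\lesssim\ve_A^2+B_A^2/R .
\]
Let $R\to\infty$, and then $A\to\infty$. Under \eqref{noconc}, the elements of $\cQ_\psi$ also have uniformly small charge near the origin, by Fatou's lemma. So we may also let $\rho\to0$. This proves (ii).

Since \eqref{bdd} implies \eqref{noconc}, part (iii) follows for $j\ge\frac32$. For $j=\frac12$ it follows from Proposition \ref{low} and \eqref{wave}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Theorem \ref{thm2}(iii) and \eqref{class}, the resolution holds with $\Phi(t)=e^{i\vartheta(t)}Q_{\lambda(t)}$. If $Q=0$, take $\lambda=0$. The terms $\Phi(t)$ and $\Psi_G(t)$ are asymptotically orthogonal, by \eqref{tight} if $Q\ne0$. Conservation of charge then gives
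\[
\lambda(t)\|Q\|_{L^2}^2\to\|\psi(0)\|_{L^2}^2-2\pi\|G\|_{L^2}^2 .
\]
If $Q\ne0$, it follows that $\lambda(t)$ has a limit $\lambda\ge0$. The map $\lambda\mapsto Q_\lambda$ is continuous from $[0,\infty)$ to $L^2$, so $\lambda(t)$ can be replaced by $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The map $W$ is smooth with bounded derivative. It is therefore globally Lipschitz on $L^2$, and continuous with linear growth on $H^1$. Duhamel's formula gives a unique global solution in $C([0,\infty);H^1)$, and uniqueness preserves the vorticity. For $j\ge\frac32$, apply Theorem \ref{thm2}(ii), Lemma \ref{nc} and \eqref{class}. For $j=\frac12$, apply Proposition \ref{low} and \eqref{wave}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (a) follows from Proposition \ref{omega}.

For (b), the resolution gives $\|Q_\lambda\|_{L^2}\le\|\psi(0)\|_{L^2}$ and $\|Q_\lambda\|_{L^\infty}\le\sup_t\|\psi(t)\|_{L^\infty}$. The product of the left sides is independent of $\lambda>0$.

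For (c), suppose that $\psi(t_k)$ is bounded in $H^1$ for some $t_k\to\infty$. Along a subsequence, $s\mapsto v(t_k,t_k-s)$ converges locally uniformly to some $G_*\in H^1(\R)$. By Lemma \ref{rad}, $f:=|G|^2=|G_*|^2$ belongs to $H^1(\R)$, and $Ge^{-iaf\log t_k}\to G_*$ pointwise. Since $G\neq0$, there is a bounded set $B\subset\{f'\ne0,\ f>0\}$ of positive measure. The image of $\mathbf 1_B\,ds$ under $f$ is absolutely continuous, because $f'=0$ almost everywhere on the preimage of a null set. By the Riemann--Lebesgue lemma,
\[
0=\lim_{k\to\infty}\int_BG\,\overline{G_*}\,e^{-iaf\log t_k}\,ds=\int_Bf\,ds,
\]
which is a contradiction.
\end{proof}

\appendix

\section{Proof of \eqref{class}}\label{appA}

The phase plane argument for the cubic case is close to the analysis of \cite{BF}. Let $0\ne\Phi\in\cQ$ and $f=r^{1/2}(\phi_1,\phi_2)$. With a dot denoting $r\partial_r$,
\be\label{ode}
\dot f_1=jf_1+(\mu-\nu)f_2,\qquad\dot f_2=-jf_2-(\mu+\nu)f_1 .
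\ee
The real and imaginary parts of $f$ solve the same real trace-free linear system. Their Wronskian is constant, and it vanishes because $f\to0$ at infinity. So $f$ is real up to a constant phase, and we assume that it is real.

\emph{The cubic case.} Let $P=\beta_1(f_1^4+f_2^4)+4\beta_2f_1^2f_2^2$. The quantity $jf_1f_2+P/4$ is conserved, hence zero. If a component of $f$ vanishes somewhere, then $\beta_1=0$ and the coordinate axes are invariant. In that case $f$ is a multiple of $(r^j,0)$ or $(0,r^{-j})$, and neither is in $L^2(0,\infty)$.

So $z=f_2/f_1$ is defined and nonzero, and $f_1^2\dot z=-2jf_1f_2-P=2jf_1f_2$. It follows that
\[
z=\pm(r/\lambda)^{2j},\qquad f_1^2\,\big[\beta_1(1-z^2)^2+2(\beta_1+2\beta_2)z^2\big]=-4jz
\]
for some $\lambda>0$. Decay of $f_2=zf_1$ forces $\beta_1\ne0$. The bracket cannot vanish for $z\ne0$, so $\beta_1(\beta_1+2\beta_2)>0$, and the sign of $z$ is $-\operatorname{sgn}\beta_1$. This gives \eqref{Q} up to scaling and sign. Conversely, \eqref{Q} solves \eqref{ode} by substitution. It satisfies $|f|\sim r^{-j}$ at infinity, so it has finite charge exactly when $j>\frac12$.

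\emph{The saturable case.} Here \eqref{ode} is a linear system with matrix $\operatorname{diag}(j,-j)+O(r)$, and the perturbation is integrable in $\log r$ near $r=0$. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CoLe}, it has a basis of solutions $r^j((1,0)+o(1))$ and $r^{-j}((0,1)+o(1))$ as $r\to0$. Since $f\in L^2$, we get $f=O(r^j)$. This excludes $\kappa=0$, as $f$ would then grow at infinity.

Put $y=|f|^2/r$, $U(y)=y-\log(1+y)$ and $\mathcal E=jf_1f_2+\frac\kappa2r^2U(y)$. Then $\mathcal E\to0$ both as $r\to0$ and as $r\to\infty$. However,
\[
\dot{\mathcal E}=\tfrac\kappa2r^2\big(2U(y)-yU'(y)\big),\qquad(2U-yU')'=\frac{y^2}{(1+y)^2},
\]
so $\mathcal E$ is strictly monotone. This contradiction shows that $\cQ=\{0\}$. \qed

\section{Proof of Lemma \ref{planch}}\label{appB}

Write $X=(u,v)$, and take the Fourier transform in $t$. For a fixed frequency $\omega$, the functions $y=\hat v+\hat u$ and $z=\hat v-\hat u$ are bounded on $(0,L]$ and solve
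\[
y'=\frac jry-i\omega z+\Theta_1,\qquad z'=-\frac jrz-i\omega y+\Theta_2,\qquad|\Theta|=\sqrt2\,|\widehat{\cL X}| .
\]
By the theorems of Plancherel and Minkowski, it suffices to prove that, uniformly in $\omega$,
\be\label{freq}
r^{1/4}|(y,z)(r)|\lesssim L^{1/4}|(y,z)(L)|+\int_0^L\xi^{1/4}|\Theta(\xi)|\,d\xi .
\ee

For $\omega\ne0$ and $\Theta=0$, the quantity $e=|y|^2+|z|^2-\frac{2j}{\omega r}\operatorname{Im}(y\bar z)$ satisfies $e'=\frac{2j}{\omega r^2}\operatorname{Im}(y\bar z)$. For $|\omega|r\ge2j$ it is comparable to $|y|^2+|z|^2$, and $|e'|\le\frac{2j}{|\omega|r^2}e$. So the propagator is uniformly bounded in that range. By Gronwall's inequality it is also uniformly bounded for $\frac12\le|\omega|r\le2j$. Duhamel's formula gives \eqref{freq} for $r\ge r_0:=\min(L,(2|\omega|)^{-1})$.

For $r\le r_0$ we use that $r^jz\to0$ at the origin, and write
\begin{align*}
y(r)&=(r/r_0)^jy(r_0)-\int_r^{r_0}(r/\xi)^j(\Theta_1-i\omega z)\,d\xi,\\
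z(r)&=\int_0^r(\xi/r)^j(\Theta_2-i\omega y)\,d\xi .
\end{align*}
Since $j\ge\frac14$, the finite quantity $m=\sup_{r\le r_0}r^{1/4}(|y|+|z|)$ satisfies
\[
m\le r_0^{1/4}|y(r_0)|+|\omega|r_0\,m+\int_0^{r_0}\xi^{1/4}|\Theta|\,d\xi .
\]
As $|\omega|r_0\le\frac12$, estimate \eqref{freq} follows. \qed

\end{document}
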